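\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Zin}{Z^{\mathrm{in}}}
\newcommand{\Zdel}{Z^{\mathrm{del}}}
\newcommand{\Eval}{\textsc{Eval}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\title{On the Complexity of the Method of Interlacing Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The method of interlacing families shows that a random sum of rank-one matrices has an outcome whose norm is at most the largest root $\lambda$ of its expected characteristic polynomial. It solved the Kadison--Singer problem, but it does not say how to find the outcome. We give a randomized algorithm that finds an outcome of norm at most $(1+\eps)\lambda$ in time $m^{O(\log\log m)}$ for every fixed $\eps>0$, where $m$ is the number of possible summands. The best previous bound was $2^{\widetilde O(m^{1/3})}$. The algorithm applies whenever the summands are selected by a determinantal point process, which covers independent random vectors and random spanning trees. For general $\eps$ its running time is $(m/\eps)^{O(\log\log m+\log(1/\eps))}$.

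Technically, we replace the largest root by a potential that only requires the polynomial at distance about $1/\log m$ from its roots, and we evaluate the polynomial there by a recursion of depth $O(\log\log m)$. As consequences we obtain, in the same time, 1) the bounds of Marcus, Spielman and Srivastava and of Anari and Oveis Gharan up to a factor $1+\eps$, and 2) a $(1+\eps)$-approximation to the largest root of any mixed characteristic polynomial. We do not obtain polynomial time.
\end{abstract}

\section{Introduction}

Selecting a subset of vectors with small spectral norm is a basic step in sparsification, in discrepancy theory and in the construction of expanders. Many of the sharpest existence results for this task come from the method of interlacing families. A natural setting for the method is that of Determinantal Point Processes (DPPs). A DPP on $[m]$ with marginal kernel $M$, where $0\preceq M\preceq I$, is a random set $S$ with $\Pr(T\subseteq S)=\det M_{T,T}$ for all $T\subseteq[m]$. Given vectors $v_1,\dots,v_m\in\C^d$, the polynomial
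\begin{equation}\label{eq:expected}
\E\,\det\Big(xI-\sum_{e\in S}v_ev_e^*\Big)
\end{equation}
has only real roots. If $\lambda$ is the largest one, then some $S$ in the support satisfies $\norm{\sum_{e\in S}v_ev_e^*}\le\lambda$ \cite{MSS15,AO14}. Two special cases account for most applications.
\begin{itemize}
\item \emph{Independent vectors.} The ground set is split into parts, and $S$ takes one element from each part independently. Then \eqref{eq:expected} is a mixed characteristic polynomial. The bound on its largest root in \cite{MSS15} solved the Kadison--Singer problem.
\item \emph{Random bases.} The set $S$ is a random basis of a linear matroid, for instance a random spanning tree. This case gives spectrally thin trees \cite{AO14}.
\end{itemize}

The existence proof decides the elements one at a time, and each decision compares the largest roots of two polynomials. Celis, Deshpande, Kathuria, Straszak and Vishnoi \cite{CDKSV} singled out the computation of these roots as the natural route to an algorithm. They related the coefficients to partition-constrained DPPs and computed the top $k$ of them in time $m^{O(k)}$. Anari, Oveis Gharan, Saberi and Srivastava \cite{AOSS18} used the top coefficients to find an outcome of norm at most $(1+\eps)\lambda$ in time $2^{\widetilde O(m^{1/3})}$ for fixed $\eps$.

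There are two obstacles to doing better. First, errors in the root add up over $m$ decisions, so a direct simulation needs precision $1/m$. Second, near its largest root the polynomial is an alternating sum with enormous cancellation. The recent approximation scheme for mixed discriminants \cite{CL26} estimates every coefficient, but such estimates do not determine the root to the required precision \cite{AOSS18}.

This paper addresses both obstacles, and brings the running time down to $m^{O(\log\log m)}$.

\subsection{Our Framework and Results}

By the Cauchy--Binet formula, the coefficients of \eqref{eq:expected} are sums of products of two principal minors. We treat the two factors symmetrically.

\begin{definition}[System]
A \emph{system} is a list of $m$ pairs $(a_e,b_e)\in\C^d\times\C^r$. If $A$ and $B$ are the Gram matrices of the $a_e$ and of the $b_e$, its polynomial is
\[
Z(t)=\sum_{T\subseteq[m]}(-t)^{|T|}\det A_{T,T}\,\det B_{T,T}.
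\]
By Lemma~\ref{lem:series} we have $Z(t)=\prod_k(1-\lambda_kt)$ with $\lambda_k>0$. We write $\lambda=\max_k\lambda_k$, with $\lambda=0$ if $Z=1$, and
\[
P(t)=-\frac{tZ'(t)}{Z(t)}=\sum_{j\ge1}p_jt^j,\qquad p_j=\sum_k\lambda_k^j .
\]
\end{definition}

If $a_e=v_e$ and $B=M$, then \eqref{eq:expected} equals $x^dZ(1/x)$, so the two meanings of $\lambda$ agree. Only Gram matrices matter, so we assume $d,r\le m$. We also assume $m\ge16$ and $0<\eps\le 1/2$. Running times count arithmetic operations on real numbers, square roots, comparisons and biased coin flips.

\begin{theorem}[Rounding]\label{thm:main}
There is a randomized algorithm which, given a marginal kernel $M$, vectors $v_1,\dots,v_m$ and $\eps$, outputs with probability at least $2/3$ a set $S$ in the support of the DPP with
\[
\Big\lVert\sum_{e\in S}v_ev_e^*\Big\rVert\le(1+\eps)\lambda .
\]
Its running time is $(m/\eps)^{O(\log\log m+\log(1/\eps))}$.
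\end{theorem}

The time is $m^{O(\log\log m)}$ for every $\eps\ge1/\mathrm{polylog}(m)$, and it is $m^{O(\log m)}$ for $\eps=1/\mathrm{poly}(m)$. The guarantee is relative to the value of $\lambda$ on the given instance. Hence any upper bound on $\lambda$, however it is proved, becomes constructive up to the factor $1+\eps$.

The proof has two parts. In Section~\ref{sec:round} we replace $\lambda$ by a weighted sum of the power sums $p_j$. We show that we can always either decide some element without increasing this potential, or decrease the potential by slightly relaxing the target. The total relaxation is $O(\eps)$, and the potential only has to resolve the roots at scale $\eps^2/\log(m/\eps)$.

The second part evaluates $Z$ at that scale.

\begin{theorem}[Evaluation Close to the Roots]\label{thm:eval}
There is a randomized algorithm with the following guarantee. Its input is a system with $\lambda\le1$, numbers $0<y\le1$ and $n\ge\max\{m,1/y\}$, and a point $t$ with $|t|\le1$ and $|\Im t|\ge y$. With probability at least $1-1/n$ it outputs $\widehat Z$ with $|\widehat Z-Z(t)|\le|Z(t)|/n$. Its running time is $n^{O(\log\log n+\log(1/y))}$.
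\end{theorem}

To prove this (Section~\ref{sec:eval}) we write $Z(t)$ as the expected determinant of a random matrix that is built in small steps. Each step has a free phase, which can be chosen so that the two outcomes of the step do not cancel. A fixed polynomial accuracy in this choice is enough for an unbiased estimator of bounded variance. We obtain that accuracy by extrapolating from points farther from the roots, where we use the same algorithm recursively.

\begin{corollary}[Largest Root]\label{cor:root}
Given a system and $\eps$, one can compute $\Lambda$ with $\lambda\le\Lambda\le(1+\eps)\lambda$, with probability at least $2/3$, in time $(m/\eps)^{O(\log\log m+\log(1/\eps))}$. In particular this applies to the mixed characteristic polynomial of $k$ positive semidefinite $d\times d$ matrices, with $m=kd$.
\end{corollary}

\begin{corollary}[Kadison--Singer]\label{cor:ks}
The following can be found within the time bound of Theorem~\ref{thm:main}.
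\begin{enumerate}
\item Let $w_1,\dots,w_k$ be independent random vectors of total support size $m$, with $\sum_i\E\,w_iw_i^*=I$ and $\E\norm{w_i}^2\le\eta$. One can find an outcome with $\norm{\sum_iw_iw_i^*}\le(1+\eps)(1+\sqrt\eta)^2$.
\item Let $M$ be a projection with diagonal entries at most $\eta_1$. Let $v_1,\dots,v_m$ be real vectors with $\sum_ev_ev_e^*=I$ and $\norm{v_e}^2\le\eta_2$, and put $\eta=\eta_1+\eta_2$. One can find $S$ in the support with $\norm{\sum_{e\in S}v_ev_e^*}\le(1+\eps)(4\eta+2\eta^2)$.
\end{enumerate}
\end{corollary}

These results fall short of polynomial time. The exponent $\log\log m$ is the depth of the recursion in Section~\ref{sec:eval}, and we do not know how to remove it.

\subsection{Other Related Work}

The algorithm of \cite{AOSS18} was extended to hyperbolic polynomials in \cite{ZZ23}, again in subexponential time. Cohen \cite{Coh16} made one particular interlacing family constructive in polynomial time, by computing its polynomials exactly.

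Polynomial-time algorithms for Kadison--Singer signings were found recently by Ezeunala and Jiang \cite{EJ26}, Kathuria \cite{Kat26}, and Jadbabaie, Saberi and Sra \cite{JSS26}. They use other potentials and achieve the worst-case discrepancy bound up to a constant factor. As far as we know, they give no guarantee relative to $\lambda$. For signings of bipartite graphs the exact Ramanujan bound is attained in polynomial time \cite{JSS26,Xu26}, by a repair procedure that uses the graph structure. Comparing with the best outcome, rather than with $\lambda$, is NP-hard \cite{SZ22}. For $t<0$ the sum $Z(t)$ has no cancellation, and Chen and Liu \cite{CL26} give an FPRAS for it.

Several ideas below have earlier sources. Power sums as a proxy for $\lambda$, and the suggestion to track a better conditioned quantity, are from \cite{AOSS18}. Trading a barrier potential against a moving target goes back to \cite{BSS12}. Random signs inside a determinant are from \cite{GG81}. Turning rough counts into samples, and samples into accurate counts, is from \cite{JVV86,SJ89}. Extrapolation inside a zero-free region is Barvinok's method \cite{Bar16}.

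\section{Products of Determinantal Point Processes}\label{sec:facts}

We regard $a_e$ and $b_e$ as orthogonal vectors in $\C^d\oplus\C^r$. For a matrix $W$ let $\partial_W$ be the derivative in direction $W$, and for a vector $u$ write $\partial_u=\partial_{uu^*}$. The determinant and all its derivatives are affine in direction $uu^*$, so $\partial_u^2$ annihilates them. For $s\in[0,\infty)^m$ define
\[
F_s(X)=\prod_{e=1}^m\big(1-s_e\,\partial_{a_e}\partial_{b_e}\big)\det X .
\]
For a scalar $t$, the symbol $F_t$ means that every $s_e$ equals $t$. Expanding the product shows that, for $Y,Y'\succ0$,
\begin{equation}\label{eq:block}
F_t(Y\oplus Y')=\det Y\cdot\det Y'\cdot\widetilde Z(t),
\end{equation}
where $\widetilde Z$ is the polynomial of the system $(Y^{-1/2}a_e,\,Y'^{-1/2}b_e)$. In particular $F_t(I)=Z(t)$ and $F_1(xI)=x^{d+r}Z(x^{-2})$.

\begin{fact}\label{fact:stable}
Let $H$ be Hermitian. Then $x\mapsto F_s(xI-H)$ is monic of degree $d+r$ and has real roots $\mu_k$. For every vector $u$,
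\[
\frac{\partial_uF_s}{F_s}(xI-H)=\sum_k\frac{\omega_k}{x-\mu_k},\qquad\text{where }\omega_k\ge0\text{ and }\sum_k\omega_k=\norm u^2 .
\]
\end{fact}

\begin{proof}
A real polynomial is \emph{real stable} if it has no zero with all variables in the open upper half-plane. The polynomial
\[
\det\Big(xI-H+zuu^*+\sum_ez_ea_ea_e^*+\sum_ez'_eb_eb_e^*\Big)
\]
is real stable \cite{BB08}. The operator $1-s_e\partial_{z_e}\partial_{z'_e}$ preserves real stability, because its symbol $1-s_eww'$ is real stable \cite{BB10}. So does setting a variable to $0$, provided the result is not zero. Hence $F_s(xI-H)+z\,\partial_uF_s(xI-H)$ is real stable in $(x,z)$.

It follows that the $\mu_k$ are real and that the ratio has nonpositive imaginary part when $\Im x>0$. The ratio is asymptotic to $\norm u^2/x$ at infinity. This gives the partial fraction expansion.
\end{proof}

We call a power series \emph{nonnegative} if all its coefficients are nonnegative, and we write $D=t\,\frac{d}{dt}$.

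\begin{lemma}\label{lem:series}
We have $Z(t)=\prod_k(1-\lambda_kt)$ with at most $m$ factors and $\lambda_k>0$. Let $u\ne0$ lie in $\C^d$ or in $\C^r$, and put $\gamma_u(t)=\partial_uF_t(I)/F_t(I)$. Then
\[
\gamma_u(t)=\sum_k\frac{\omega_k}{1-\nu_kt}=\frac{\norm u^2}{1-g(t)},
\]
where $\omega_k\ge0$, $\sum_k\omega_k=\norm u^2$, $0\le\nu_k\le\lambda$, and $g$ is a nonnegative series with $g(0)=0$.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:stable} with $H=0$ and $s=1$. The nonzero $\mu_k$ are the numbers $\pm\sqrt{\lambda_k}$, which proves the first claim. By homogeneity the ratio in Fact~\ref{fact:stable} equals $x^{-1}\gamma_u(x^{-2})$. This function is odd, so it equals $\sum_k\omega_kx/(x^2-\mu_k^2)$. This gives the first formula with $\nu_k=\mu_k^2$.

The second formula is a case of a theorem of Kaluza \cite{Kal28}, and we recall the reason. The zeros $\nu'_j$ of $G(x)=\sum_k\omega_k/(x-\nu_k)$ interlace its poles, so they are nonnegative, and
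\[
\frac{\norm u^2}{G(x)}=x-c-\sum_j\frac{\omega'_j}{x-\nu'_j}\qquad\text{with }c\ge0,\ \omega'_j\ge0 .
\]
Substitute $x=1/t$ and use $G(1/t)=t\gamma_u(t)$.
\end{proof}

The next lemma isolates one element $e$. Let $\Zdel$ be the polynomial of the system with $e$ deleted. If $b_e\ne0$, let $\Zin$ be the polynomial of the system in which $e$ is deleted and the other $b_f$ are projected onto $b_e^\perp$.

\begin{lemma}\label{lem:element}
Suppose $\pi=\norm{b_e}^2>0$. Let $\gamma$ be the series $\gamma_{a_e}$ of the system defining $\Zin$, with $\gamma=0$ if $a_e=0$. There is a nonnegative series $\tilde g$ with $\tilde g(0)=0$ such that
\[
\Zdel=\Zin\,(1-\tilde g),\qquad Z=\Zin\,(1-\tilde g-\pi t\gamma).
\]
Moreover $\partial_{b_e}F_t(I)=\pi\Zin$.
\end{lemma}

\begin{proof}
Let $G$ be $F_t$ with the factor for $e$ omitted. The Gram determinant of $b_e$ together with $(b_f)_{f\in T}$ is $\pi$ times the Gram determinant of the projected $b_f$. Therefore $\partial_{b_e}G(Y\oplus I)$ is $\pi$ times the polynomial $F_t(Y\oplus I)$ of the projected system.

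Thus $\pi\Zin/\Zdel$ is the series $\gamma_{b_e}$ of the deleted system, and Lemma~\ref{lem:series} gives the first formula. Next,
\[
Z=G(I)-t\,\partial_{a_e}\partial_{b_e}G(I)=\Zdel-\pi t\gamma\,\Zin .
\]
Finally $\partial_{b_e}F_t=\partial_{b_e}G$, because $\partial_{b_e}^2$ annihilates $G$.
\end{proof}

\begin{lemma}\label{lem:bounds}
Suppose $\lambda\le1$.
\begin{enumerate}
\item Shrinking some of the $a_e$, or deleting elements, does not increase $\lambda$.
\item $\sum_e\norm{b_e}^2a_ea_e^*\preceq I$ and $\sum_e\norm{a_e}^2b_eb_e^*\preceq I$. In particular $\norm{a_e}\norm{b_e}\le1$.
\item For $s\in[0,1]^m$, the roots of $x\mapsto F_s(xI-H)$ have absolute value at most $1+\norm H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Elements with $b_e=0$ have no effect. For any other element, scaling $a_e$ by $\sqrt s$ scales $\gamma$ by $s$ in Lemma~\ref{lem:element}. So every $p_j$ is nondecreasing in $s$. Since $\lambda=\lim_jp_j^{1/j}$, the first claim follows.

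For $u\in\C^d$, formula \eqref{eq:block} shows that the coefficient of $t$ in $\gamma_u$ is $\sum_e\norm{b_e}^2|u^*a_e|^2$. By Lemma~\ref{lem:series} it is at most $\lambda\norm u^2$. The same argument applies to $u\in\C^r$.

For $H=0$, the third claim follows from the first. In general, Fact~\ref{fact:stable} gives
\[
F_s(xI-H+uu^*)=F_s(xI-H)\Big(1+\sum_k\frac{\omega_k}{x-\mu_k}\Big),
\]
which is nonzero for $x>\max_k\mu_k$. So the largest root is monotone in $H$. Comparing $H$ with $\norm HI$ bounds it by $1+\norm H$. The smallest root is treated symmetrically.
\end{proof}

\section{Rounding with a Truncated Potential}\label{sec:round}

In this section we prove Theorem~\ref{thm:main}. We use Corollary~\ref{cor:root} and Lemma~\ref{lem:sums} as subroutines. Their proofs do not depend on this section.

Write $M$ as the Gram matrix of vectors $b_1,\dots,b_m\in\C^m$. Then $\sum_eb_eb_e^*\preceq I$. Add $m$ further elements with $v_e=0$, and choose their vectors $b_e$ so that $\sum_eb_eb_e^*=I$. The enlarged DPP has a projection kernel, its support consists of the bases among the $b_e$, and its restriction to the original elements is the original DPP. The polynomial $Z$ is unchanged. So it suffices to find a basis with small norm. We keep the letter $m$ for the new number of elements. If $\lambda=0$ any basis will do, so we assume $\lambda>0$.

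We fix the parameters
\[
\delta=\frac1{\lceil100/\eps\rceil},\qquad \beta_0=\frac L\delta,\qquad\tau=\frac\delta{\beta_0},\qquad K=\frac{4L}\tau,\qquad N=6K,\qquad\rho=1-6\delta,
\]
where $L$ is the least positive integer with $2^L\ge8mL^2\delta^{-4}$. Thus $L=O(\log(m/\eps))$.

\subsection{States and Moves}

A \emph{state} consists of a matrix $Y\succ0$ and vectors $b_e\in\C^r$, indexed by the undecided elements, with $\sum_eb_eb_e^*=I_r$. Its system is $(Y^{-1/2}v_e,b_e)$. There are three moves.
\begin{itemize}
\item \emph{Accept $e$.} This is legal if $b_e\ne0$ and $Y-\rho v_ev_e^*\succ0$. Replace $Y$ by $Y-\rho v_ev_e^*$, remove $e$, and project the other $b_f$ onto $b_e^\perp$. The dimension $r$ drops by one.
\item \emph{Reject $e$.} This is legal if $\norm{b_e}<1$. Remove $e$ and replace each other $b_f$ by $(I-b_eb_e^*)^{-1/2}b_f$.
\item \emph{Inflate.} Replace $Y$ by $(1+1/N)Y$.
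\end{itemize}
Each move produces a state. When $r$ reaches $0$, the accepted elements form a basis among the original $b_e$.

Fix $e$ with $\pi=\norm{b_e}^2>0$, and use the notation of Lemma~\ref{lem:element} for the system of the state. Put
\[
g_1=t\gamma,\qquad g_0=\frac{\tilde g}{1-\pi},\qquad g=(1-\pi)g_0+\pi g_1 .
\]
If $\pi=1$, then $b_e$ is orthogonal to the other $b_f$, so $\tilde g=0$ and we put $g_0=0$. The series $g_0$ and $g_1$ are nonnegative and vanish at $0$.

By \eqref{eq:block} and affinity in rank-one directions, rejecting $e$ gives the polynomial $(\Zdel-\pi\Zin)/(1-\pi)$. Accepting $e$ is legal exactly when $\rho\gamma(0)<1$. The polynomials of the current state, of the state after rejecting, and of the state after accepting are therefore
\begin{equation}\label{eq:three}
\Zin(1-g),\qquad\Zin(1-g_0),\qquad\Zin\,\frac{1-\rho\gamma}{1-\rho\gamma(0)} .
\end{equation}

We also need an identity that sums over all elements. Since $\sum_eb_eb_e^*=I_r$, Euler's formula gives $\sum_e\partial_{b_e}F_t(I)=rZ-tZ'$. Write $\pi_e=\norm{b_e}^2$, and write $h_e=1/(1-g)$ for the series $g$ belonging to $e$. Then Lemma~\ref{lem:element} gives
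\begin{equation}\label{eq:euler}
\sum_{e:\,\pi_e>0}\pi_eh_e=r+P .
\end{equation}

\subsection{The Potential}

Let $c_j=1$ for $j\le K$ and $c_j=(1-\tau)^{j-K}$ for $j>K$. For a nonnegative series $u=\sum_ju_jt^j$ put $\av u=\sum_jc_ju_j\in[0,\infty]$. The potential of a state is
\[
\Phi=\av P,\qquad\text{and we write }\Psi=\log(1+\Phi).
\]
For a nonnegative series $w$ with $w(0)<1$, put $\varphi(w)=\av{Dw/(1-w)}$. By \eqref{eq:three}, the three states have potentials
\begin{equation}\label{eq:threepot}
\Phi^{\mathrm{in}}+\varphi(g),\qquad\Phi^{\mathrm{in}}+\varphi(g_0),\qquad\Phi^{\mathrm{in}}+\varphi(\rho\gamma),
\end{equation}
where $\Phi^{\mathrm{in}}\ge0$ is the potential of $\Zin$.

The weights satisfy $(1-\tau j)c_ic_j\le c_{i+j}\le c_ic_j$. Hence, for nonnegative series $u$ and $w$ with $\av u$, $\av w$ and $\av{Dw}$ finite,
\begin{equation}\label{eq:mult}
\av u\big(\av w-\tau\av{Dw}\big)\le\av{uw}\le\av u\av w .
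\end{equation}
The upper bound needs no finiteness assumption. It implies that
\begin{equation}\label{eq:geom}
\av w<1\quad\Longrightarrow\quad\Big\langle\frac1{1-w}\Big\rangle\le\frac1{1-\av w}\quad\text{and}\quad\varphi(w)\le\frac{\av{Dw}}{1-\av w}.
\end{equation}

The following lemma takes the place of the interlacing step.

\begin{lemma}\label{lem:step}
Suppose that $r\ge1$, $\Phi<\infty$ and $\av{DP}\le\beta_0(1+\Phi)$. Then some legal acceptance or rejection does not increase $\Phi$.
\end{lemma}

\begin{proof}
By \eqref{eq:euler},
\[
\sum_e\pi_e\av{Dh_e}=\av{DP}\le\beta_0(r+\Phi)=\beta_0\sum_e\pi_e\av{h_e}.
\]
So some $e$ with $\pi=\pi_e>0$ has $\av{Dh}\le\beta_0\av h<\infty$, where $h=h_e$. Put $f=(Dg)\,h$ and $\phi=\av f=\varphi(g)\le\Phi$. If $\phi=0$, then $g=0$ and $\gamma=0$, and accepting $e$ changes nothing. So assume $\phi>0$.

Since $Dh=fh$ and $\tau\beta_0=\delta$, inequality \eqref{eq:mult} gives $\av{Dh}\ge(1-\delta)\phi\av h$. Therefore
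\[
\tau\phi\le\theta:=\frac\delta{1-\delta}.
\]

For $\sigma\in\{0,1\}$ let $E_\sigma=Dg_\sigma+g_\sigma f$. These are nonnegative series, and
\begin{equation}\label{eq:avg}
(1-\pi)E_0+\pi E_1=Dg+gf=f .
\end{equation}
So both $\av{E_\sigma}$ are finite, and so are $\av{g_\sigma}\le\av{Dg_\sigma}$. Applying \eqref{eq:mult} to the product $fg_\sigma$ gives
\begin{equation}\label{eq:E}
\av{E_\sigma}\ge(1-\theta)\av{Dg_\sigma}+\phi\av{g_\sigma}.
\end{equation}

\emph{Case 1: $\av{E_1}\le(1+3\theta)\phi$.} We accept $e$. Let $w=\rho\gamma=\rho g_1/t$. Since $c_{j-1}\le c_j/(1-\tau)$, inequality \eqref{eq:E} gives
\[
\av{Dw}+\phi\av w\le\frac\rho{1-\tau}\big(\av{Dg_1}+\phi\av{g_1}\big)\le\frac{\rho(1+3\theta)}{(1-\tau)(1-\theta)}\,\phi<\phi .
\]
The last step uses $\rho=1-6\delta$ and $\tau\le\delta\le1/200$. Thus $w(0)\le\av w<1$, so the move is legal. By \eqref{eq:geom} we have $\varphi(w)\le\phi$.

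\emph{Case 2: $\av{E_1}>(1+3\theta)\phi$.} By \eqref{eq:avg} we have $\pi<1$ and $\av{E_0}<\phi$. We reject $e$. From \eqref{eq:E} and \eqref{eq:geom} we get $\av{g_0}<1$ and $\varphi(g_0)\le\phi/(1-\theta)$. So $h_0=1/(1-g_0)$ has $\av{h_0}<\infty$, and
\[
\tau\av{Dh_0}\le\tau\varphi(g_0)\av{h_0}\le\frac\theta{1-\theta}\av{h_0}.
\]
By \eqref{eq:avg} we have the identity
\[
(Dg_0)\,h_0-f=(E_0-f)h_0=\frac\pi{1-\pi}\,(f-E_1)\,h_0 .
\]
Now use both sides of \eqref{eq:mult}:
\[
\varphi(g_0)-\phi\le\frac\pi{1-\pi}\,\av{h_0}\,\phi\Big(1-(1+3\theta)\frac{1-2\theta}{1-\theta}\Big)\le0,
\]
where the last step holds because $\theta\le1/3$.

In both cases \eqref{eq:threepot} completes the proof.
\end{proof}

We record two estimates, in which $\lambda$ refers to the system of the state. First, $\lambda^K\le p_K\le\Phi$, so
\begin{equation}\label{eq:lam}
\Psi\le L\quad\Longrightarrow\quad\lambda\le e^{\tau/4}.
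\end{equation}
Second, $c_j\le e^{4L-\tau j}$ for all $j$. So if $\lambda\le e^{\tau/2}$, then
\begin{equation}\label{eq:tail}
\sum_{j>N}jc_jp_j\le me^{4L}\sum_{j>N}je^{-\tau j/2}\le me^{4L}\cdot\frac2\tau\cdot\frac4\tau e^{-6L}\le e^{-L}.
\end{equation}

\begin{lemma}\label{lem:inflate}
If $\Psi\le L$ and $\av{DP}>\beta_0(1+\Phi)$, then inflating decreases $\Psi$ by at least $\beta_0/(3N)$.
\end{lemma}

\begin{proof}
Inflating multiplies $p_j$ by $(1+1/N)^{-j}$, which is at most $1-j/(2N)$ for $j\le N$. By \eqref{eq:lam} and \eqref{eq:tail}, the potential $\Phi$ decreases by at least
\[
\frac{\av{DP}-e^{-L}}{2N}\ge\frac{\beta_0(1+\Phi)}{3N}. \qedhere
\]
\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\zeta=1/(4m)$. We first explain how to estimate the potential of a state. By Corollary~\ref{cor:root}, compute $\Lambda$ within a factor $1+\tau/10$ of the value $\lambda$ of its system.
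\begin{itemize}
\item If $\Lambda>1+\tau/2$, then $\lambda>e^{\tau/4}$, so $\Psi>L$ by \eqref{eq:lam}. Report $\widehat\Psi=\infty$.
\item Otherwise, rescale the system by $1+\tau/2$ and use Lemma~\ref{lem:sums} to compute $p_1,\dots,p_N$ within $\zeta/(2N)$. This needs only $n=\mathrm{poly}(m/\eps)$, because $\tau N=24L$. By \eqref{eq:tail} we obtain $\Phi$ within $\zeta$, and hence an estimate $\widehat\Psi$ with $|\widehat\Psi-\Psi|\le\zeta$.
\end{itemize}
Logarithms are used only to compare two estimates, which can be done through the ratio of the values $1+\Phi$.

From now on $\lambda$ refers to the input. The algorithm is as follows.
\begin{enumerate}
\item Compute $\Lambda_0\in[\lambda,(1+\delta)\lambda]$ and set $Y=Y_0=(1+\delta)\Lambda_0I$.
\item While $r\ge1$, do the following.
\begin{enumerate}
\item Compute $\widehat\Psi$ for the current state and for the result of every legal acceptance and rejection.
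\item If one of these moves increases $\widehat\Psi$ by at most $2\zeta$, make it. Otherwise inflate.
\end{enumerate}
\item Output the set $S$ of accepted elements.
\end{enumerate}

Assume that all subroutine calls succeed. Initially $\Phi\le m\sum_{j\ge1}(1+\delta)^{-j}=m/\delta$, so $\Psi\le L-1$. There are at most $m$ acceptances and rejections, and each increases $\Psi$ by at most $4\zeta$. Inflating never increases $\Psi$. Hence $\Psi\le L$ throughout.

When the algorithm inflates, every legal acceptance or rejection would increase $\Psi$. By Lemma~\ref{lem:step} we then have $\av{DP}>\beta_0(1+\Phi)$, and by Lemma~\ref{lem:inflate} the value of $\Psi$ drops by at least $\beta_0/(3N)$. Since $\Psi\ge0$, the number $q$ of inflations is at most $3NL/\beta_0=3N\delta$.

The matrix $Y+\rho\sum_{e\text{ accepted}}v_ev_e^*$ is unchanged by acceptances and rejections. An inflation increases it by a factor of at most $1+1/N$. Since $Y\succ0$ at the end,
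\[
\Big\lVert\sum_{e\in S}v_ev_e^*\Big\rVert\le\frac{(1+1/N)^q\norm{Y_0}}\rho\le\frac{e^{3\delta}(1+\delta)^2}{1-6\delta}\,\lambda\le(1+\eps)\lambda .
\]

We stop the algorithm after $m+3N\delta$ iterations in any case. It makes $\mathrm{poly}(m/\eps)$ subroutine calls, and taking medians of repetitions makes all of them succeed with probability at least $2/3$. Since $\log(1/\tau)=O(\log\log m+\log(1/\eps))$, each call takes the stated time.
\end{proof}

\section{Evaluation Close to the Roots}\label{sec:eval}

In this section we prove Theorem~\ref{thm:eval}. Choose $x$ with $x^{-2}=t$ and $\Im x>0$. Then $\Im x\ge|\Im t|/2$ and $Z(t)=x^{-d-r}F_1(xI)$. So, after halving $y$, it suffices to evaluate $F_1(xI)$ for $\Im x\ge y$. Put
\[
\kappa=\frac1{\lceil16/y\rceil},\qquad T=\frac m{\kappa^2},\qquad\xi=\frac1{4T}.
\]
A \emph{configuration} is a pair $(H,s)$, where $H$ is Hermitian and $s\in[0,1]^m$ has entries that are multiples of $\kappa^2$. We write $f_{H,s}(x)=F_s(xI-H)$. Our goal is $f_{0,1}(x)$, and $f_{H,0}(x)$ is a determinant.

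\subsection{A Walk without Cancellation}

Fix an element $e$ and write $a=a_e$ and $b=b_e$. For a complex number $\omega$ with $|\omega|=1$ let
\[
W_\omega=\omega\,ab^*+\bar\omega\,ba^*,\qquad\beta_\omega(x)=\frac{\partial_{W_\omega}F_s}{F_s}(xI-H).
\]
Note that $\beta_\omega=(\Re\omega)\beta_1+(\Im\omega)\beta_i$.

\begin{lemma}\label{lem:split}
If $s_e\ge\kappa^2$ and $\sigma=\pm1$, then
\[
f_{H-\sigma\kappa W_\omega,\;s-\kappa^2\mathbf 1_e}=(1+\sigma\kappa\beta_\omega)\,f_{H,s}.
\]
Moreover $|\beta_\omega(x)|\le2\norm a\norm b/\Delta$, where $\Delta$ is the distance from $x$ to the roots of $f_{H,s}$.
\end{lemma}

\begin{proof}
Write $W=W_\omega$. For invertible $X$, let $\Gamma=[a\ b]^*X^{-1}[a\ b]$. Then
\[
\det\big(X+\alpha W+zaa^*+z'bb^*\big)=\det X\cdot\det\left(I_2+\begin{pmatrix}z&\alpha\omega\\\alpha\bar\omega&z'\end{pmatrix}\Gamma\right).
\]
This has degree at most $2$ in $(\alpha,z,z')$, and its quadratic part is a multiple of $zz'-\alpha^2$. So the identities $\partial_W^2=-2\partial_a\partial_b$ and $\partial_W\partial_a\partial_b=0$ hold on the determinant and on all its derivatives.

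Let $G=F_{s-\kappa^2\mathbf 1_e}$. Since $\partial_a^2=0$ on these polynomials, $F_s=(1-\kappa^2\partial_a\partial_b)G$. Therefore
\[
G(X+\sigma\kappa W)=\big(G+\sigma\kappa\,\partial_WG-\kappa^2\partial_a\partial_bG\big)(X)=\big(F_s+\sigma\kappa\,\partial_WF_s\big)(X).
\]

Because $a\perp b$, we have $W=u_+u_+^*-u_-u_-^*$ with $\norm{u_\pm}^2=\norm a\norm b$. The bound now follows from Fact~\ref{fact:stable}.
\end{proof}

The two values in Lemma~\ref{lem:split} average to $f_{H,s}$ for every choice of $\omega$. If $\beta_\omega$ is real and $\kappa|\beta_\omega|<1$, they also have the same argument. This suggests the following \emph{walk} from a configuration $(H,s)$, at a point $x$ with $\Im x\ge y/2$. While $s\ne0$, repeat these steps.
\begin{enumerate}
\item Take the first $e$ with $s_e>0$. Obtain estimates $\widehat\beta_1$ and $\widehat\beta_i$ of $\beta_1(x)$ and $\beta_i(x)$.
\item Choose $\omega$ on the unit circle so that $\widehat\beta=(\Re\omega)\widehat\beta_1+(\Im\omega)\widehat\beta_i$ is real.
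\item Draw $\sigma=\pm1$ with probability $(1+\sigma\kappa\widehat\beta)/2$.
\item Replace $(H,s)$ by $(H-\sigma\kappa W_\omega,\ s-\kappa^2\mathbf 1_e)$.
\end{enumerate}
The walk has at most $T$ steps. Its output is
\[
\Xi=\frac{\det(xI-H_{\mathrm{final}})}{\prod_k(1+\sigma_k\kappa\widehat\beta^{(k)})},
\]
where $\sigma_k$ and $\widehat\beta^{(k)}$ are the values used in step $k$. We call an estimate \emph{accurate} if its error is at most $\xi/2$.

\begin{lemma}\label{lem:walk}
Suppose all estimates are accurate. They may be random and may depend on the past. Then
\[
\E\,\Xi=f_{H,s}(x)\qquad\text{and}\qquad|\Xi-f_{H,s}(x)|\le|f_{H,s}(x)| .
\]
For every constant $c$ there is $R_0=O((\log n)/y)$ such that, with probability at least $1-n^{-c}$, every matrix $H'$ visited by the walk satisfies $\norm{H'-H}\le R_0$.
\end{lemma}

\begin{proof}
All roots are real, so Lemmas~\ref{lem:bounds} and~\ref{lem:split} give $|\beta_\omega|\le4\norm{a_e}\norm{b_e}/y\le1/(4\kappa)$. Also $|\widehat\beta-\beta_\omega|\le\xi$. Hence $\kappa|\widehat\beta|\le1/2$, and the probabilities are valid.

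Consider the current value of $f$ divided by the product accumulated so far. By Lemma~\ref{lem:split}, one step multiplies it by
\[
\frac{1+\sigma\kappa\beta_\omega}{1+\sigma\kappa\widehat\beta}.
\]
This factor has conditional mean $1$ and differs from $1$ by at most $2\xi=1/(2T)$. Since $(1+1/(2T))^T<2$, the first two claims follow.

For the last claim, let $W_k$ be the matrix used in step $k$, and write
\[
\sigma_k\kappa W_k=X_k+\kappa^2\widehat\beta^{(k)}W_k,\qquad X_k=(\sigma_k-\kappa\widehat\beta^{(k)})\kappa W_k .
\]
The $X_k$ are martingale differences, and
\[
X_k^2\preceq4\kappa^2\big(\norm{b_e}^2a_ea_e^*+\norm{a_e}^2b_eb_e^*\big),
\]
where $e$ is the element used in step $k$. These upper bounds are deterministic, and by Lemma~\ref{lem:bounds} they sum to at most $4I$. The matrix Azuma inequality \cite[Theorem 7.1]{Tro12} says that a sum of such differences in dimension $d+r$ has norm at least $z$ with probability at most $2(d+r)e^{-z^2/32}$. A union bound over the $T$ partial sums bounds all of them by $O(\sqrt{\log n})$, with probability at least $1-n^{-c}$.

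Every partial sum of the remaining terms has the form $\sum_e(z_ea_eb_e^*+\bar z_eb_ea_e^*)$, where $|z_e|\le4\norm{a_e}\norm{b_e}/y+\xi$. By Cauchy--Schwarz and Lemma~\ref{lem:bounds}, all unit vectors $u,u'$ satisfy
\[
\sum_e\norm{a_e}\norm{b_e}\,|u^*a_e|\,|b_e^*u'|\le1 .
\]
So this partial sum has norm at most $4/y+m\xi\le4/y+1$.
\end{proof}

Averaging independent walks reduces the error as much as we like, while the accuracy $\xi$ required of the estimates stays fixed. This is what keeps the accuracy from deteriorating along the recursion.

\subsection{Extrapolation}

\begin{lemma}\label{lem:extra}
Let $0<\varrho\le1/16$, $0<\alpha<1$ and $|\upsilon|=1$. Let $\psi$ be holomorphic on a neighborhood of the closed unit disc, with $|\psi|\le1$ on the disc. There is $\ell=O(\log(2/\alpha))$ with the following property. From the values of $\psi$ at the nodes $\upsilon\varrho^2k/\ell$ for $k=1,\dots,\ell$, each given within $\varrho^2\alpha^5/512$, one can compute $\psi(w)$ within $\alpha$ for any $|w|\le\varrho$, in time $\mathrm{poly}(\ell)$.
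\end{lemma}

\begin{proof}
Let $\ell$ be the least positive integer with $\varrho^{\ell/2}\le\alpha/4$, and use Lagrange interpolation. With exact values, Hermite's integral formula on the unit circle bounds the error by
\[
\frac{(2\varrho)^\ell}{(1-\varrho)^{\ell+1}}\le2(4\varrho)^\ell\le2\varrho^{\ell/2}\le\frac\alpha2 .
\]
The absolute values of the Lagrange basis polynomials at $w$ sum to at most
\[
\sum_{k=1}^\ell\frac{(2\ell/\varrho)^{\ell-1}}{(k-1)!\,(\ell-k)!}=\Big(\frac4\varrho\Big)^{\ell-1}\frac{\ell^\ell}{\ell!}\le\Big(\frac{11}\varrho\Big)^\ell\le\varrho^{-2\ell}\le\frac{256}{\varrho^2\alpha^4},
\]
where the last step uses the minimality of $\ell$. So the errors in the data contribute at most $\alpha/2$.
\end{proof}

\subsection{The Recursion}

\begin{proof}[Proof of Theorem~\ref{thm:eval}]
Let $R=C((\log n)/y)^2$, where the constant $C\ge1$ is chosen last. We define heights $y_0>y_1>\dots>y_J$ in two stages.
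\begin{itemize}
\item Let $J_1\ge0$ be least with $16^{2^{J_1}}\ge4/\xi$. For $0\le j\le J_1$ put $\varrho_j=16^{-2^{J_1-j}}$ and $y_j=R/\varrho_j$. Thus $\varrho_{j-1}=\varrho_j^2$ and $\varrho_j\ge n^{-O(1)}$.
\item For $j>J_1$ put $y_j=\frac{31}{32}y_{j-1}$, and stop at the first index $J$ with $y_J\le y$.
\end{itemize}
Then $y_J\ge y/2$ and $J=O(\log C+\log\log n+\log(1/y))$.

We construct routines $\Eval_0,\dots,\Eval_J$. An input $(H,s,x)$ is \emph{admissible} for $\Eval_j$ if
\[
\Im x\ge y_j\qquad\text{and}\qquad\norm H\le R-2-(j+1)(R_0+1).
\]
On such an input, $\Eval_j$ will return $f_{H,s}(x)$ with relative error at most $n^{-c_0}$, with probability at least $1-n^{-c_1}$. Here $c_0,c_1\ge1$ are absolute constants that do not depend on $j$.

The routine $\Eval_j$ runs walks from $(H,s)$ at the point $x$. We first explain how it obtains accurate estimates at a configuration $(H',s')$ with $\norm{H'-H}\le R_0$. Let $\beta$ stand for $\beta_1$ or $\beta_i$ at this configuration.

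For $j=0$ the estimate $0$ is accurate, because $|\beta(x)|\le2/y_0\le\xi/2$.

For $j\ge1$, consider any point $x'$ with $\Im x'\ge y_{j-1}$. By Lemma~\ref{lem:split}, the value $\beta(x')$ is determined by the ratio of two values of $f$. Both inputs are admissible for $\Eval_{j-1}$, since $\kappa\norm{W_\omega}\le1$. So two calls give $\beta(x')$ within $O(n^{-c_0}/\kappa)$. We pass from such points to $x$ by Lemma~\ref{lem:extra}, as follows.
\begin{itemize}
\item Suppose $j\le J_1$. By Lemma~\ref{lem:bounds}, the roots of $f_{H',s'}$ lie in $[-(R-1),R-1]$. So $w\mapsto\beta(R/w)$ is holomorphic and bounded by $2$ on the closed unit disc. The target $w=R/x$ satisfies $|w|\le\varrho_j$. With $\varrho=\varrho_j$ and $\upsilon=-i$, the nodes correspond to points of height at least $R/\varrho_j^2=y_{j-1}$.
\item Suppose $j>J_1$. Put $x_0=x+iy_{j-1}/32$, so that $\Im x_0\ge y_{j-1}$. The function $w\mapsto\beta(x_0+wy_{j-1}/2)$ is holomorphic and bounded by $4/y$ on the closed unit disc. The target is $w=-i/16$. With $\varrho=1/16$ and $\upsilon=i$, the nodes correspond to points of height at least $y_{j-1}$.
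\end{itemize}
In both cases we need $O(\log n)$ node values, each to accuracy $n^{-O(1)}$ with an absolute exponent. We fix $c_0$ large enough to supply this accuracy.

A \emph{trial} averages the outputs of $\lceil40n^{2c_0}\rceil$ independent walks. It makes $n^{O(1)}$ calls to $\Eval_{j-1}$, with an exponent that depends only on $c_0$. If a walk meets an undefined operation or an invalid probability, it returns $0$.

To analyze a trial, compare it with an ideal trial in which every inaccurate estimate is replaced by the exact value. Lemma~\ref{lem:walk} applies to the ideal walks. By Chebyshev's inequality, the ideal trial has relative error at most $n^{-c_0}/2$ with probability at least $9/10$. The real and ideal trials coincide unless an ideal walk moves farther than $R_0$, or a call on an admissible input fails. Choose $c_1$, and then the constant $c$ in Lemma~\ref{lem:walk}, so large that these events have total probability at most $1/10$.

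The routine $\Eval_j$ runs $O(c_1\log n)$ independent trials and takes the medians of their real and imaginary parts. This achieves the stated accuracy and success probability.

The constants chosen so far do not depend on $C$. We now take $C$ so large that $(J+1)(R_0+1)\le R-2$. This is possible because $R_0=O((\log n)/y)$ and $J$ grows only logarithmically in $C$. Then $(0,1,x)$ is admissible for $\Eval_J$.

Each routine performs $n^{O(1)}$ operations and makes $n^{O(1)}$ calls to the previous one. So the total time is $n^{O(J)}=n^{O(\log\log n+\log(1/y))}$.
\end{proof}

\section{Power Sums and the Largest Root}\label{sec:sums}

\begin{lemma}\label{lem:sums}
Let $0<\tau\le1/2$, and let $n\ge\max\{m,\ 1/\tau,\ (1-\tau)^{-N}\}$. Given a system with $\lambda\le1$, one can compute $p_1,\dots,p_N$ within $1/n$, with probability at least $1-1/n$, in time $n^{O(\log\log n+\log(1/\tau))}$.
\end{lemma}

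\begin{proof}
Write $\Zdel_e$ for the polynomial with $e$ deleted. Counting each set $T$ once for each of its elements gives $\sum_e(Z-\Zdel_e)=tZ'$. Therefore
\[
P=\sum_e\Big(\frac{\Zdel_e}Z-1\Big).
\]
By Lemma~\ref{lem:element} each summand is a nonnegative series. So for $|t|\le1-\tau/2$, both $P$ and the summands are bounded by $2m/\tau$. The deleted systems also have $\lambda\le1$, by Lemma~\ref{lem:bounds}. We apply Theorem~\ref{thm:eval} with a polynomially larger $n$. It gives $P(t)$ to any fixed inverse polynomial accuracy whenever $|t|\le1-\tau/2$ and $|\Im t|\ge\tau/64$.

Now let $|t_0|=1-\tau$ and $\Im t_0\ge0$. Apply Lemma~\ref{lem:extra} to a rescaling of the function
\[
w\mapsto P(t_0+i\tau/64+w\tau/4),
\]
with $\varrho=1/16$, $\upsilon=i$ and target $w=-i/16$. This gives $P(t_0)$ to inverse polynomial accuracy. Complex conjugation handles the case $\Im t_0<0$.

Let $N'>N$ be a power of two of size $O((\log n)/\tau)$ with $m(1-\tau)^{N'}\le1/(4n)$. For $1\le j\le N$,
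\[
\frac{(1-\tau)^{-j}}{N'}\sum_{z^{N'}=1}P\big((1-\tau)z\big)z^{-j}=p_j+\sum_{k\ge1}p_{j+kN'}(1-\tau)^{kN'}.
\]
The last sum is at most $1/(2n)$. Errors in the values of $P$ are amplified by at most $(1-\tau)^{-N}\le n$, so accuracy $1/(2n^2)$ suffices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:root}]
Compute $p_1=\sum_e\norm{a_e}^2\norm{b_e}^2$ directly. It lies in $[\lambda,m\lambda]$, and if it is $0$ we are done. Put $\vartheta=1-\eps/4$, and let $N$ be least with $\vartheta^{-N}\ge4m$.

Start with $\Lambda=p_1$, and maintain the invariant $\lambda\le\Lambda$. Apply Lemma~\ref{lem:sums} to the system rescaled by $\Lambda$, to estimate $p_N/\Lambda^N$ within $\vartheta^N/4$.
\begin{itemize}
\item If the estimate is below $\frac34\vartheta^N$, then $\lambda<\vartheta\Lambda$. Replace $\Lambda$ by $\vartheta\Lambda$ and repeat.
\item Otherwise $m(\lambda/\Lambda)^N\ge\vartheta^N/2$, so $\lambda\ge\vartheta^2\Lambda$. Output $\Lambda$, which is at most $(1+\eps)\lambda$.
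\end{itemize}
There are $O((\log m)/\eps)$ rounds. The statement about mixed characteristic polynomials follows from the next section.
\end{proof}

\section{Mixed Characteristic Polynomials and Kadison--Singer}

The mixed characteristic polynomial of positive semidefinite matrices $A_1,\dots,A_k\in\C^{d\times d}$ is
\[
\mu[A_1,\dots,A_k](x)=\prod_{i=1}^k(1-\partial_{A_i})\det X\,\Big|_{X=xI}.
\]
Write $A_i=\sum_{j=1}^da_{ij}a_{ij}^*$, and let $b_{ij}$ be the $i$-th standard basis vector of $\C^k$. Then $\det B_{T,T}$ is $1$ if $T$ contains at most one element from each part, and it is $0$ otherwise. Since $\partial_{A_i}=\sum_j\partial_{a_{ij}}$, we get
\[
\mu[A_1,\dots,A_k](x)=x^dZ(1/x).
\]
This is the connection with partition-constrained DPPs used in \cite{CDKSV}. It completes the proof of Corollary~\ref{cor:root}.

\begin{proof}[Proof of Corollary~\ref{cor:ks}]
Suppose $w_i$ takes the value $v_{ij}$ with probability $q_{ij}>0$. Let $M$ be block diagonal, with $i$-th block $(\sqrt{q_{ij}q_{ij'}})_{j,j'}$. The DPP with this kernel picks one value for each $w_i$, independently and with the given probabilities. So \eqref{eq:expected} is the mixed characteristic polynomial of the matrices $\E\,w_iw_i^*$ \cite[Theorem 4.1]{MSS15}. Under the hypotheses of the first part, its largest root is at most $(1+\sqrt\eta)^2$ \cite[Theorem 5.1]{MSS15}.

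In the second part the DPP is a homogeneous strongly Rayleigh measure with marginals at most $\eta_1$. The main theorem of \cite{AO14} is proved by showing that the largest root of \eqref{eq:expected} is then at most $4\eta+2\eta^2$.

In both cases Theorem~\ref{thm:main} finds the required outcome.
\end{proof}

\end{document}
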